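\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\ga{\gamma}
\newcommand\de{\delta}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\eps{\varepsilon}
\newcommand\ZZ{\mathbb Z}
\newcommand\GT{\mathbb{GT}}
\newcommand\E{\mathbb E}
\newcommand\PP{\operatorname{Prob}}
\newcommand\Pl{\operatorname{Pl}}
\newcommand\Err{\operatorname{Err}}
\newcommand\Sym{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Vershik--Kerov theorem for Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

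\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
The dual object $\Om$ of the infinite-dimensional unitary group parameterizes the limits of normalized Schur polynomials in a growing number of variables (Vershik and Kerov, 1982). The same is true for Jack polynomials (Okounkov and Olshanski, 1998). We prove it for Macdonald polynomials normalized at the point $(1,\dots,1)$, for all $q,t\in(-1,1)$.

We deduce that both the Martin boundary and the minimal boundary of the Gelfand--Tsetlin graph with Macdonald multiplicities are equal to $\Om$. This is a $(q,t)$-version of the Edrei--Voiculescu theorem. Its one-sided case is Kerov's conjecture on Macdonald-positive specializations, proved by Matveev in 2019. Our argument is independent of his, and it also determines the Martin boundary of the Young graph with Macdonald multiplicities.
\end{abstract}

\section{Introduction}

\subsection{Origin of the problem}

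The spectral measures of harmonic analysis on $U(\infty)$ live on an infinite-dimensional space $\Om$ (Olshanski \cite{Ol03}). This space has three descriptions. It is the set of extreme characters of $U(\infty)$, or equivalently of normalized two-sided totally positive sequences (Edrei \cite{Ed}, Voiculescu \cite{Vo}). It is the boundary of the Gelfand--Tsetlin graph. Finally, it is the set of limits of normalized irreducible characters of $U(N)$, and its coordinates are the growth rates of rows and columns (Vershik--Kerov \cite{VK82}). Okounkov and Olshanski \cite{OO} extended this picture to Jack polynomials.

Gorin and Olshanski \cite{GO} proposed to deform the harmonic analysis further, in parallel with Macdonald's $(q,t)$-deformation. The first thing to deform is the dual object, and here one must choose the point at which the Macdonald polynomial $P_\la$ is normalized.

One choice is a geometric progression with ratio $t$, where a product formula and the label--argument symmetry are available. This case is well understood: see Gorin \cite{G12} and \cite{GO} for $q=t$, Cuenca \cite{Cu} and Olshanski \cite{Ol21} for two parameters, and Van Peski \cite{VP} for $q=0$. The boundaries obtained in this way consist of infinite lattice configurations and do not resemble $\Om$.

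The other choice is the point $(1,\dots,1)$, the unit element of the group. It leads to the direct analog of the Vershik--Kerov problem, which is to find all limits of
\begin{equation}\label{eq-ratio}
\frac{P_{\la(N)}(u_1,\dots,u_K,1^{N-K};q,t)}{P_{\la(N)}(1^N;q,t)},\qquad N\to\infty .
\end{equation}
There is no closed formula even for the denominator, so the binomial formula of \cite{OO} and the contour integrals of \cite{Cu} do not apply.

What is known here concerns the minimal boundary in the one-sided situation, where $\la$ is a partition. Kerov \cite{Ke} conjectured in 1992 a description of the Macdonald-positive specializations of the algebra of symmetric functions, and Matveev \cite{Mat} proved it. A law of large numbers for the corresponding measures was obtained by Bufetov and Petrov \cite{BP} in a Hall--Littlewood case and recently by Gorin \cite{G26} at the Macdonald level. These results do not give the asymptotics along a prescribed sequence of diagrams, and they do not cover signatures with entries of both signs. To our knowledge both questions were open.

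\subsection{Main results}

Throughout, $q$ and $t$ are arbitrary numbers in $(-1,1)$. We obtain three results.

\medskip
1. \textit{The asymptotics of Macdonald polynomials.} The functions \eqref{eq-ratio} converge if and only if the rows, the columns and the sizes of the positive and negative parts of $\la(N)$, divided by $N$, have finite limits. The limit function is an explicit product (Theorem \ref{thm1}).

\medskip
2. \textit{The $(q,t)$-version of the Edrei--Voiculescu theorem.} The Martin and minimal boundaries of the Gelfand--Tsetlin graph with Macdonald multiplicities both coincide with $\Om$. This classifies the two-sided Macdonald-positive sequences and yields a law of large numbers (Theorems \ref{thm2} and \ref{thm3}).

\medskip
3. \textit{The asymptotic form of Kerov's conjecture.} The Martin boundary of the Young graph with Macdonald multiplicities is the Thoma simplex, and convergence to the boundary means convergence of the row and column frequencies (Theorem \ref{thm4}).

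\medskip
The idea is that estimates up to a factor $e^{o(N)}$ suffice. The function \eqref{eq-ratio} is the generating function of an exchangeable sequence. If the law of this sequence is dominated, up to such a factor, by a product measure, then its empirical distribution is concentrated, and exchangeability identifies the limit exactly. Long rows and columns are handled by the Pieri rule and an explicit construction. The rest of the diagram is handled by a superexponential bound, which is strong enough to absorb any difference between Macdonald and Schur weights.

Comparison with a product measure is familiar from the estimation of spectra of density matrices (Keyl--Werner \cite{KW}). Our way of cutting a diagram into lines is close to the slicing of hooks in Teyssier--Th\'evenin \cite{TT}. Approximations of skew Macdonald polynomials by monomials, akin to the factorization in Lemma \ref{lem-lower}, appear in \cite{G26}. We do not use the results of \cite{Mat} or \cite{G26}, and we do not construct analogs of the zw-measures on the new boundary.

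\subsection{Organization of the paper}

Section \ref{sect2} introduces the links and estimates their weights. The theorems are stated in Section \ref{sect3}. Section \ref{sect4} treats diagrams without long rows or columns. Sections \ref{sect5} and \ref{sect6} prove the sufficiency and the necessity of linear growth. The proofs of the theorems are completed in Section \ref{sect7}.

\section{The Gelfand--Tsetlin graph and Macdonald links}\label{sect2}

We fix $\varrho\in(0,1)$ with $|q|,|t|\le\varrho$. The letters $C,c$ denote positive constants that may change from line to line. For Laurent polynomials or series, $F\le G$ means inequality between all coefficients.

\subsection{Patterns and links}

Let $\GT_N$ be the set of signatures $\la=(\la_1\ge\dots\ge\la_N)\in\ZZ^N$, and let $|\la|=\sum\la_i$. For $j\in\ZZ$, the \emph{length of column $j$} is $\la'_j=\#\{i:\la_i\ge j\}$. The partition $\la^+$ has columns $\la'_j$, $j\ge1$, and the partition $\la^-$ has columns $N-\la'_j$, $j\le0$. We set $\|\la\|=|\la^+|+|\la^-|$.

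Signatures $\mu\in\GT_{N-1}$ and $\la\in\GT_N$ interlace, $\mu\prec\la$, if and only if $\theta_j:=\la'_j-\mu'_j\in\{0,1\}$ for all $j$. The Macdonald Laurent polynomials are symmetric and satisfy
$$
P_\la(x_1,\dots,x_N)=\sum_{\mu\prec\la}\psi_{\la/\mu}\,P_\mu(x_1,\dots,x_{N-1})\,x_N^{|\la|-|\mu|},
$$
where
\begin{equation}\label{eq-psi}
\psi_{\la/\mu}=\prod_{j<j':\ \theta_j=0,\ \theta_{j'}=1} r(j'-j,\ \mu'_j-\mu'_{j'}-1),
\end{equation}
$$
r(a,l)=\frac{\mathsf b(a-1,l)}{\mathsf b(a,l)},\qquad \mathsf b(a,l)=\frac{1-q^at^{l+1}}{1-q^{a+1}t^l}>0 .
$$
This is \cite[VI (6.24), (7.13$'$)]{Mac}, with each ratio $b_\mu(s)/b_\la(s)$ written as a telescoping product over the boxes added to the row of $s$. The weights are invariant under shifts of all entries and under the reflection $\la\mapsto(-\la_N,\dots,-\la_1)$, which inverts the variables of $P_\la$. We have
\begin{equation}\label{eq-decay}
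|\log\mathsf b(a,l)|+|\log r(a+1,l)|\le C\varrho^{a+l},\qquad a,l\ge0 .
\end{equation}

A \emph{pattern} with top row $\la$ is a chain $\varnothing=\la^{(0)}\prec\la^{(1)}\prec\dots\prec\la^{(N)}=\la$. Its \emph{weight} $w$ is the product of the $\psi$'s, and its \emph{content} is the sequence $k_n=|\la^{(n)}|-|\la^{(n-1)}|$. The \emph{random pattern} with top row $\la$ has probability $w/P_\la(1^N)$. It is the Markov chain defined by the \emph{links}
$$
\La^N_{N-1}(\la,\mu)=\psi_{\la/\mu}\,P_\mu(1^{N-1})/P_\la(1^N).
$$
Since $\E\,u_1^{k_1}\cdots u_N^{k_N}=P_\la(u_1,\dots,u_N)/P_\la(1^N)$, the variables $k_1,\dots,k_N$ are exchangeable.

For partitions, patterns are semistandard tableaux, and \eqref{eq-psi} also defines weights of skew tableaux. We write $\dim(\la/\mu)$ for the total weight of the standard tableaux of shape $\la/\mu$, and $\dim\la=\dim(\la/\varnothing)$. Distances between boxes are taken in the $\ell^1$ metric.

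\subsection{Estimates of the weights}

An \emph{ascent} of $\mu\prec\la$ is a column $j$ with $\theta_j=0$, $\theta_{j+1}=1$. Write $\theta^{(n)}_j$ for the increments at step $n$ of a pattern. A \emph{turn} is a pair $(j,n)$ with $\theta_j^{(n)}\ne\theta_j^{(n+1)}$. A standard tableau $T$ \emph{refines} a semistandard tableau $S$ if $S(z)<S(z')$ implies $T(z)<T(z')$.

\begin{lemma}\label{lem-weights}
{\rm(i)} $|\log\psi_{\la/\mu}|$ is at most $C$ times the number of ascents. This number exceeds neither the number of entries of $\mu$ nor $\|\la\|-\|\mu\|$.

{\rm(ii)} A pattern with $\tau$ turns has $|\log w|\le C_1\tau$, where $C_1$ depends only on $q,t$.

{\rm(iii)} If $T$ refines $S$, then $|\log w(S)-\log w(T)|\le C\sum\varrho^{|z-z'|}$, the sum being over pairs $z\ne z'$ with $S(z)=S(z')$.
\end{lemma}

\begin{proof}
(i) Every pair $j<j'$ in \eqref{eq-psi} straddles an ascent, and the sum of $\varrho^{j'-j}$ over the pairs straddling a given place is bounded. An ascent $j$ is an entry of $\mu$. It also produces a new box, in column $j+1$ of $\la^+$ or in column $j$ of $\la^-$.

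(ii) Fix $j<j'$ and split the steps with $(\theta_j,\theta_{j'})=(0,1)$ into maximal intervals. Within an interval the difference of the two column lengths strictly decreases, so the interval contributes at most $C\varrho^{j'-j}$ by \eqref{eq-decay}. No interval starts at step $1$, so each is preceded by a turn in column $j$ or $j'$. Now sum over the pairs.

(iii) Each box $z$ contributes to $w(T)$ one factor $r$ for every column to its left. The same factors occur in $w(S)$, except for the columns that contain a box $z'$ with $S(z')=S(z)$. In such a factor the two arguments of $r$ add up to at least $|z-z'|-1$.
\end{proof}

Thus a tableau with $n$ boxes has $|\log w|\le Cn$. Call a box of $S$ \emph{$L$-bad} if another box with the same letter lies within distance $L$. Boxes with a given letter form a horizontal strip, so (iii) gives
\begin{equation}\label{eq-refine}
|\log w(S)-\log w(T)|\le C\bigl(\#\{L\text{-bad boxes}\}+n\varrho^L\bigr).
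\end{equation}

\subsection{Removing rows and columns}

Set
$$
\Pi(u)=\frac{(tu;q)_\infty}{(u;q)_\infty}=\sum_{m\ge0}\pi_mu^m,\qquad \pi_m=\frac{(t;q)_m}{(q;q)_m}\in[c,C],\qquad \sum_m g_m(x)u^m=\prod_i\Pi(ux_i).
$$
By the Pieri rules \cite[VI (6.24)]{Mac}, multiplication by $g_m$ and by the elementary polynomial $e_m$ has nonnegative matrix in the basis $P_\la$.

\begin{lemma}\label{lem-peel}
{\rm(i)} $P_{\mu+(1^m)}\le e_mP_\mu$.

{\rm(ii)} Let $\la_1>0$, and let $\mu\in\GT_N$ be obtained from $\la$ by deleting $\la_1$ and inserting a zero. Then $P_\la\le Cg_{\la_1}P_\mu$.

{\rm(iii)} If $\nu^+$ and $\nu^-$ have at most $m$ rows, then $P_\nu(x)\le e^{C(m+1)}P_{\nu^+}(x)P_{\nu^-}(x^{-1})$.

Claims {\rm(i)} and {\rm(ii)} also hold for the coefficients in the Macdonald basis.
\end{lemma}

\begin{proof}
In (i) the Pieri coefficient equals $1$. In (ii) it is the product of $b_\la(s)/b_\mu(s)$ over the boxes in columns $1,\dots,\la_1$. Row $i+1$ of $\la$ cancels against row $i$ of $\mu$, leaving $\prod_{j=1}^{\la_1}\mathsf b(\la_1-j,\la'_j-1)\ge c$.

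For (iii), a pattern is determined by the two tableaux formed by its positive and negative parts. Its weight differs from the product of their weights by the factors with $j\le0<j'$. At step $n$ their logarithms add up to at most $C\min(1,\varrho^{n-2m})$ in absolute value.
\end{proof}

\section{The boundary}\label{sect3}

\subsection{Preliminaries on boundaries}\label{sect3.1}

We use the terminology of \cite[Section 3.1]{GO}. A \emph{coherent system} is a sequence of probability measures $M_N$ on $\GT_N$ with $M_N\La^N_{N-1}=M_{N-1}$. It defines a random infinite pattern. The extreme coherent systems form the \emph{minimal boundary}. A sequence $\la(N)\in\GT_N$ is \emph{regular} if, for every $K$, the law of row $K$ of the random pattern with top row $\la(N)$ converges to a probability measure. The coherent systems arising as such limits form the \emph{Martin boundary}. For an extreme system, almost every infinite pattern is regular and represents that system (the reverse martingale theorem; see \cite[Section 6]{OO}).

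A probability measure $M$ on $\GT_K$ is determined by the function
\begin{equation}\label{eq-gen}
\sum_\mu M(\mu)\,P_\mu(u_1,\dots,u_K)/P_\mu(1^K),\qquad |u_1|=\dots=|u_K|=1,
\end{equation}
that is, by the law of $(k_1,\dots,k_K)$. Indeed, the $P_\mu$ are orthogonal on the torus with respect to a continuous weight that is positive almost everywhere. This is \cite[VI (9.5)]{Mac}, which extends analytically to all our $q,t$.

\subsection{The space $\Om$}

A point $\om\in\Om$ consists of four nonincreasing summable sequences $(\al_i^\pm)$, $(\be^\pm_i)$ of nonnegative numbers with $\be_1^++\be_1^-\le1$, and two numbers $\ga^\pm\ge0$.

For $\al\ge0$ let $p(\al)\in[0,1)$ be the unique solution of $p\,\Pi'(p)/\Pi(p)=\al$. Then $R_\al(u)=\Pi(p(\al)u)/\Pi(p(\al))$ is the generating function of a distribution with mean $\al$. Define
$$
\Phi_\om(u)=e^{\ga^+(u-1)+\ga^-(u^{-1}-1)}\prod_{i\ge1}R_{\al_i^+}(u)R_{\al_i^-}(u^{-1})\bigl(1+\be_i^+(u-1)\bigr)\bigl(1+\be_i^-(u^{-1}-1)\bigr).
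$$
For $q=t$ this is Voiculescu's function.

The function $\Phi_\om$ determines $\om$. Its least pole in $(1,\infty)$ is $1/p(\al^+_1)$, and there is none if $\al_1^+=0$. Dividing by $R_{\al_1^+}$ and repeating, we find all $\al_i^+$, and likewise all $\al_i^-$. What remains does not involve $q,t$, and it determines $\be^\pm,\ga^\pm$ as in the classical case.

\begin{definition}
We call $\la(N)\in\GT_N$ a \emph{Vershik--Kerov sequence} with parameter $\om$ if
$$
\frac{\la^\pm_i(N)}N\to\al_i^\pm,\qquad \frac{(\la^\pm(N))'_i}N\to\be_i^\pm,\qquad \frac{|\la^\pm(N)|}N\to\ga^\pm+\sum_i(\al_i^\pm+\be_i^\pm).
$$
\end{definition}

Every $\om$ occurs in this way. Every sequence with $\|\la(N)\|=O(N)$ has a Vershik--Kerov subsequence. Below, $N$ may always run over an arbitrary sequence tending to infinity.

\subsection{Formulation of results}

\begin{theorem}\label{thm1}
For a sequence $\la(N)\in\GT_N$ the following are equivalent:

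{\rm(i)} it is regular;

{\rm(ii)} the functions \eqref{eq-ratio} with $K=1$ converge uniformly on the unit circle;

{\rm(iii)} it is a Vershik--Kerov sequence.

If its parameter is $\om$, then for every $K$ the functions \eqref{eq-ratio} converge to $\Phi_\om(u_1)\cdots\Phi_\om(u_K)$ uniformly on the torus.
\end{theorem}

Let $M^{(\om)}$ denote the coherent system represented by such a sequence.

\begin{theorem}\label{thm2}
The map $\om\mapsto M^{(\om)}$ is a bijection of $\Om$ onto the Martin boundary, which coincides with the minimal boundary.

Let $\Phi(u)=\sum_{m\in\ZZ}\varphi_mu^m$ with $\varphi_m\ge0$ and $\sum\varphi_m=1$. The product $\Phi(u_1)\cdots\Phi(u_N)$ is, for every $N$, a series in the $P_\la$, $\la\in\GT_N$, with nonnegative coefficients if and only if $\Phi=\Phi_\om$ for some $\om\in\Om$.
\end{theorem}

\begin{theorem}\label{thm3}
Under $M^{(\om)}$, the rows of the random infinite pattern almost surely form a Vershik--Kerov sequence with parameter $\om$.
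\end{theorem}

The last theorem concerns the Young graph. Let $Q_\mu$ be the Macdonald symmetric functions dual to the $P_\mu$.

\begin{theorem}\label{thm4}
Let $\la(n)$ be a partition of $n$. The ratios $\dim(\la(n)/\mu)/\dim\la(n)$ converge for all $\mu$ if and only if the limits $\al_i=\lim\la_i(n)/n$ and $\be_i=\lim\la_i'(n)/n$ exist for all $i$. The limit of the ratio is then $\rho(Q_\mu)$, where $\rho:\Sym\to\mathbb R$ is the homomorphism defined by
$$
\sum_m\rho(g_m)u^m=e^{\ga u}\prod_i\Pi(\al_iu/\pi_1)(1+\be_iu),\qquad \ga=1-\sum_i(\al_i+\be_i).
$$
\end{theorem}

\begin{remark}
Theorem \ref{thm2} contains Kerov's conjecture. Let a homomorphism $\rho$ be nonnegative on all $Q_\la$. Then $\rho(g_m)\le\rho(g_1)^m/\dim((m))\le C^m$. By the Cauchy identity, Theorem \ref{thm2} applies to $\sum\rho(g_m)u^m$ after rescaling $u$ and normalizing. The resulting system lives on partitions, so $\al^-,\be^-,\ga^-$ vanish by Theorem \ref{thm3}.
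\end{remark}

\section{Thin diagrams}\label{sect4}

Fix $D\ge1$. A partition $\nu$ is \emph{$\eps$-thin} if $|\nu|\le DN$ and $\nu_1,\nu'_1\le\eps N$. Constants in this section may depend on $D$.

A \emph{line} of a diagram is a row or a column. We assign the box $z=(i,j)$ of $\nu$ to row $i$ if $\nu_i\ge\nu_j'$, and to column $j$ otherwise. The length of this line is $\sigma_z=\max(\nu_i,\nu'_j)$, and the hook length of $z$ is at most $2\sigma_z$.

Given $K$ and $L$, call an entry of a standard tableau \emph{crowded} if one of the $K$ preceding entries lies within distance $L$ of it.

\begin{lemma}\label{lem-crowded}
Let $K,L,M$ and $\de>0$ be given. If $\eps$ is small enough and $\nu$ is $\eps$-thin, then the standard tableaux of shape $\nu$ with at least $\de N$ crowded entries have total weight at most $e^{-MN}\dim\nu$.
\end{lemma}

\begin{proof}
We may assume $n:=|\nu|\ge\de N$. Since all weights lie in $[e^{-CN},e^{CN}]$ and $M$ is arbitrary, it suffices to prove the claim with all weights equal to $1$. Let $f^\nu$ be the number of standard tableaux.

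Let $m_\ell$ boxes be assigned to the line $\ell$, whose length is $|\ell|$. Encode a tableau by the word that lists the lines to which the entries $1,2,\dots,n$ are assigned. The first $s$ letters of the word determine the positions of the first $s$ entries. Consider a random word whose letters are independent and equal to $\ell$ with probability $m_\ell/n\le\eps/\de$. Each tableau has probability $p_0=\prod(m_\ell/n)^{m_\ell}$. By the hook formula,
$$
f^\nu p_0\ge(2e)^{-n}\prod_\ell(m_\ell/|\ell|)^{m_\ell}\ge(2e)^{-n}e^{-2n/e},
$$
because $y\log y\ge-1/e$ and $\sum|\ell|=2n$.

Given the preceding letters, an entry can be crowded only if its letter is one of at most $2K(2L+1)$ lines. So the probability of a tableau with at least $\de N$ crowded entries is at most $2^n\bigl(2K(2L+1)\eps/\de\bigr)^{\de N}$ for small $\eps$. Divide by $f^\nu p_0$ and take $\eps$ small.
\end{proof}

\begin{proposition}\label{prop-thin}
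Let $\eta>0$. If $\eps$ is small enough and $N$ is large, then every $\eps$-thin $\nu$ satisfies, with $Z=\dim\nu\cdot N^{|\nu|}/|\nu|!$,
\begin{gather}
P_\nu(1^{N'})\ge e^{-\eta N}Z\qquad\text{for }N'\ge(1-3\eps)N,\label{eq-thin1}\\
P_\nu(x_1,\dots,x_N)\le Z\Bigl(e^{\eta N}\prod_{i=1}^N\Psi(x_i)+\Err(x)\Bigr).\label{eq-thin2}
\end{gather}
Here $\Psi$ is the generating function of a distribution within $\eta$, in total variation, of the Poisson law with mean $|\nu|/N$. The polynomial $\Err$ has nonnegative coefficients, and $\Err(1^N)\le e^{-N}$.
\end{proposition}

\begin{proof}
Let $n=|\nu|$. Choose a small $\de$, then $K\ge D/\de$ and $L\ge1$ with $D\varrho^L\le\de$, and finally a small $\eps\le\de$.

\emph{Step} 1. Let $T$ be a standard tableau with fewer than $\de N$ crowded entries. By Lemma \ref{lem-crowded}, such $T$ carry at least half of $\dim\nu$. Cut the sequence $1,\dots,n$ before every crowded entry and after every multiple of $K$. This makes $b\le2\de N$ cuts.

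Take any composition of $n$ into $N'-b$ nonnegative parts and add these $b$ cuts to it. We obtain a composition $k$ with $N'$ parts. This map is injective and does not decrease $1/\prod k_i!$. Replacing the entries of the $i$th part by the letter $i$ gives a semistandard tableau $S$ without $L$-bad boxes. Such an $S$ has exactly $\prod k_i!$ refinements. Hence \eqref{eq-refine} and the multinomial theorem give
$$
P_\nu(1^{N'})\ge e^{-C\de N}\cdot\tfrac12\dim\nu\cdot(N'-2\de N)^n/n!,
$$
which proves \eqref{eq-thin1}.

\emph{Step} 2. Suppose that $S$ has more than $2\de N$ $L$-bad boxes. Refine it by numbering equal letters from left to right. The result has at least $\de N$ crowded entries, and it comes from at most $2^{n+N}$ tableaux $S$. By Lemma \ref{lem-crowded}, these $S$ have total weight at most $e^{-N}Z$, since $Z\ge e^{-CN}\dim\nu$. They form the term $Z\Err$.

\emph{Step} 3. Any other $S$ has some content $k$ and $s_i$ bad boxes with the letter $i$, where $\sum s_i\le2\de N$. It has at least $\prod k_i!/s_i!\ge\prod(k_i-s_i)!$ refinements, and it is determined by $k$ and any one of them. By \eqref{eq-refine}, the contribution of these $S$ is at most
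$$
e^{C\de N}\dim\nu\sum_{s\le2\de N}h_s(x)\frac{(x_1+\dots+x_N)^{n-s}}{(n-s)!},
$$
where $h_s$ is the complete symmetric polynomial. Put $\ga=n/N+\de$. We have $h_s\le\de^{-s}\prod(1-\de x_i)^{-1}$ and $(\sum x_i)^m/m!\le\ga^{-m}\prod e^{\ga x_i}$. By Stirling's formula, $\ga^{-n}e^{\ga N}\le e^{2\de N}N^n/n!$ for large $N$. So the contribution is at most $e^{C\de\log(1/\de)N}Z\prod\Psi(x_i)$, where $\Psi(u)=e^{\ga(u-1)}(1-\de)/(1-\de u)$.
\end{proof}

\section{Asymptotics along Vershik--Kerov sequences}\label{sect5}

\begin{proposition}\label{prop-suff}
Along a Vershik--Kerov sequence with parameter $\om$, the vector $(k_1,\dots,k_K)$ converges in law to $K$ independent variables with generating function $\Phi_\om$.
\end{proposition}

Constants in this section may depend on $\om$, but not on $\eps$. Terms $o(N)$ may depend on $\eps$.

\subsection{Thick lines}

Let $b_j=\lim\la'_j/N$. Thus $b_j=\be_j^+$ for $j\ge1$ and $b_j=1-\be^-_{1-j}$ for $j\le0$. Take a small $\eps$ different from all $\al_i^\pm$, $b_j$ and $1-b_j$.

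Column $j$ is \emph{thick} if $\eps<b_j<1-\eps$. The thick columns form an interval $j_-<j\le j_+$, where $j_-=\max\{j:b_j>1-\eps\}$. Let $\mu^+$ be the partition with columns $\la'_j$, $j>j_+$, and let $\mu^-$ be the partition with columns $N-\la'_j$, $j\le j_-$. Row $i$ of $\mu^\pm$ is \emph{thick} if $\al_i^\pm>\eps$. Deleting the thick rows leaves partitions $\nu^\pm$. For large $N$ they are $\eps$-thin, with $D$ independent of $\eps$. Moreover $|\nu^\pm|/N\to\ga^\pm_\eps$, where $\ga_\eps^\pm\to\ga^\pm$ as $\eps\to0$.

Let $d-1$ be the number of thick lines. The parameters are summable, so $d=d(\eps)$ is integrable near $0$. Hence
\begin{equation}\label{eq-goodeps}
d\,\eps\log(1/\eps)\to0
\end{equation}
along some sequence $\eps\to0$. We take $\eps$ from this sequence.

To a thick row of frequency $\al$ and a thick column of frequency $b$ we attach the entropies
$$
H_{\rm row}(\al)=\min_{0<p<1}\bigl(\log\Pi(p)-\al\log p\bigr),\qquad H_{\rm col}(b)=-b\log b-(1-b)\log(1-b).
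$$
The minimum is attained at $p(\al)$. Both functions are concave and nonnegative, and on bounded sets they have modulus of continuity $O(x\log(1/x))$. Let $H$ be the sum of the entropies of all thick lines.

\begin{lemma}\label{lem-lower}
There is $N_1=(1-2\eps)N-o(N)$ such that
$$
P_\la(1^N)\ge\exp\bigl(NH-Cd\eps\log(1/\eps)N-o(N)\bigr)\,P_{\nu^+}(1^{N_1})P_{\nu^-}(1^{N_1}).
$$
\end{lemma}

\begin{proof}
Put $L=\lceil N^{2/3}\rceil$, $h=\lceil\eps N\rceil+L$, $N_0=2h+3dL$, $N_2=4dL$ and $N_1=N-N_0-N_2$. We build patterns in three stages of $N_0$, $N_1$ and $N_2$ steps.

There are three families of thick lines: the columns, the rows of $\mu^+$, and the rows of $\mu^-$. In each family number the lines $i=1,2,\dots$ from the longest, and let $\ell_i$ be their lengths in $\la$.

\emph{Stage} 1. We go to the signature in which the $i$th line of each family has length $s_i=h+3(d-i)L$ and the thin parts are empty. Let each column grow at every step until it reaches its target. This pattern has $O(\eps N)+o(N)$ turns, so its weight is at least $e^{-C\eps N-o(N)}$ by Lemma \ref{lem-weights}(ii).

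\emph{Stage} 2. The thin parts grow according to arbitrary tableaux of shapes $\nu^\pm$ with $N_1$ letters. The length of the $i$th thick line follows any path that stays within $L$ of the linear function going from $s_i$ to $\ell_i-3iL$. Its increments lie in $\ZZ_{\ge0}$ for a row and in $\{0,1\}$ for a column.

Neighboring thick lines then keep a gap of at least $L/2$, even between consecutive steps. Every thick row is longer by at least $L$ than all thin rows. Every thick column differs in length by at least $L$ from the columns of the two parts $\mu^\pm$, and the columns of these two parts differ from each other by at least $L$. Hence the signatures interlace.

By \eqref{eq-decay}, up to a total factor $1+o(1)$ we may keep in \eqref{eq-psi} only the pairs of columns inside one thin part and those along one thick row. The former give the weights of the two tableaux. For a thick row that grows by $m$, the latter give, with the same accuracy,
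$$
\prod_{s=1}^m\prod_{a\ge s}r(a,0)=\prod_{s=1}^m\mathsf b(s-1,0)=\pi_m .
$$
A thick column contributes $1$.

Consider a thick row of frequency $\al$, whose linear function has slope $\al'\to(\al-\eps)/(1-2\eps)>0$. The weight $\prod\pi_{m_n}$ of its path equals $e^{N_1H_{\rm row}(\al')+O(L)}$ times the probability of the path for independent increments with generating function $R_{\al'}$. By Kolmogorov's inequality, such a walk stays within $L$ of its mean with probability $1-o(1)$. So the row contributes at least $\exp(NH_{\rm row}(\al)-C\eps\log(1/\eps)N-o(N))$. The same argument with Bernoulli increments applies to a thick column.

\emph{Stage} 3. Each thick line now lacks between $0$ and $4dL$ boxes, and every column lacks between $0$ and $N_2$. Let each column grow until it reaches its length in $\la$. By Lemma \ref{lem-weights}(i), applied after a shift by $j_-$, this costs $e^{-O(d^2L)}=e^{-o(N)}$.

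Different choices at Stage 2 give different patterns, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop-suff}}

Remove the thick columns and then the thick rows by Lemma \ref{lem-peel} and its reflected version. Separate $\nu^+$ from $\nu^-$ by part (iii) of that lemma. Then use the coefficientwise bounds
\begin{gather*}
g_m(x)\le e^{NH_{\rm row}(\al)+o(N)}\prod_iR_\al(x_i),\qquad m=\al N+o(N),\\
e_m(x)\le e^{NH_{\rm col}(b)+o(N)}\prod_i(1+b(x_i-1)),\qquad m=bN+o(N).
\end{gather*}
This gives
$$
P_\la(x)\le e^{NH+C\eps N+o(N)}\,P_{\nu^+}(x)P_{\nu^-}(x^{-1})\prod_{i=1}^N\Phi^\eps(x_i),
$$
where
$$
\Phi^\eps(u)=u^{j_-}\prod_{j_-<j\le j_+}(1+b_j(u-1))\prod_{\al_i^+>\eps}R_{\al_i^+}(u)\prod_{\al_i^->\eps}R_{\al_i^-}(u^{-1}).
$$
As $\eps\to0$, the distribution with generating function $\Phi^\eps(u)e^{\ga^+_\eps(u-1)+\ga^-_\eps(u^{-1}-1)}$ tends in total variation to the one with generating function $\Phi_\om$.

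Fix a small $\eta>0$. Divide by the bound of Lemma \ref{lem-lower} and apply Proposition \ref{prop-thin} and \eqref{eq-goodeps}. For $\eps$ small and $N$ large we obtain
$$
\frac{P_\la(x)}{P_\la(1^N)}\le e^{\eta N}\prod_{i=1}^N\Psi(x_i)+\Err(x),\qquad \Err(1^N)\le e^{-N/2},
$$
where $\Err\ge0$ and $\Psi$ is a probability generating function within $\eta$ of $\Phi_\om=\sum\varphi_mu^m$ in total variation.

By Hoeffding's inequality, the proportion of $i\le N$ with $k_i=m$ differs from $\varphi_m$ by more than $\eta+\sqrt\eta$ with probability at most $2e^{\eta N}e^{-2\eta N}+e^{-N/2}$. So this proportion tends to $\varphi_m$ in probability. By exchangeability,
$$
\PP(k_1=m_1,\dots,k_K=m_K)\to\varphi_{m_1}\cdots\varphi_{m_K}.\qquad\qed
$$

\section{Tightness forces linear growth}\label{sect6}

\begin{proposition}\label{prop-nec}
Let $\la(N)\in\GT_N$ be such that the laws of $k_1$ are tight. Then $\|\la(N)\|=O(N)$, and for every $K$ the laws of $\la^{(K)}$ are tight.
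\end{proposition}

We show in turn that the content is small, that there are few turns, and that a large signature cannot have few turns.

\begin{lemma}\label{lem-squares}
Under the assumption of Proposition \ref{prop-nec}, the variables $N^{-1}\sum_{i\le N}k_i^2$ are tight.
\end{lemma}

\begin{proof}
Given $\la^{(2)}=(a,b)$ and all higher rows, the sum $k_1+k_2$ is fixed. By Lemma \ref{lem-weights}(i), the law of $k_1$ is then uniform on $[b,a]$ up to a bounded factor. By exchangeability, there is $C_0\ge1$ with the following property: transferring $j$ units from $k_i$ to $k_{i'}$, where $0\le j\le k_i-k_{i'}$, decreases the probability of a content at most $C_0$ times.

Put $\de=1/(8C_0)$. Let $B$ be the number of $i$ with $|k_i|\ge R$. By tightness, $\PP(B>\de N)$ is as small as we wish if $R$ is large. Let $n_m$ be the number of $i$ with $k_i\ge m$, where $m\ge R$. Transfer $2R$ units from some $k_i\ge m+2R$ to some $k_{i'}$ with $|k_{i'}|<R$. This is an injective operation on triples $(k,i,i')$. It increases $B$ by one and makes $k_{i'}>R$. Therefore
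$$
(N-b)\,\E[n_{m+2R};\,B\le b]\le C_0(b+1)\,\E[n_m;\,B\le b+1].
$$
For $b+1\le2\de N$ we have $C_0(b+1)\le(N-b)/2$. Iterating,
$$
\E[n_{R+2Rs};\,B\le\de N]\le2^{-s}N,\qquad 0\le s\le\de N .
$$
The same holds for negative values. So, after removing from $\{B\le\de N\}$ an event of probability $o(1)$, all $|k_i|$ are less than $R+2R\lfloor\de N\rfloor$. On the remaining event the expectation of $\sum k_i^2$ is at most $CR^2N$.
\end{proof}

Let $F_n$ be the number of turns $(j,n)$. It depends only on $\la^{(n-1)}$ and $\la^{(n+1)}$.

\begin{lemma}\label{lem-anti}
There is $c>0$, depending only on $q,t$, such that
$$
\PP\bigl(|k_n|\ge c\sqrt{F_n}\ \big|\ \la^{(n-1)},\la^{(n+1)}\bigr)\ge c .
$$
\end{lemma}

\begin{proof}
Given the two neighboring rows, the entries of $\la^{(n)}$ range over a product of intervals. Number the intervals of positive length consecutively and let $f_i$ be their lengths. The $i$th interval corresponds to a block of $f_i$ consecutive columns that turn at $n$. These blocks are disjoint and $\sum f_i=F_n$. We have $k_n=\mathrm{const}+\sum y_i$ with $y_i\in\{0,\dots,f_i\}$.

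A factor in \eqref{eq-psi} involves only two columns, and at each step a block contains at most one ascent. So by \eqref{eq-decay} the conditional weight can be written as
$$
\prod_i\phi_i(y_i)\prod_{i<i'}e^{V_{ii'}(y_i,y_{i'})},\qquad c\le\phi_i\le C,\quad 0\le V_{ii'}\le C\varrho^{i'-i}.
$$
We use the random-cluster device of Edwards and Sokal \cite{ES}. Given $y$, join $i$ to $i'$ independently with probability $1-e^{-V_{ii'}}$. Each $i$ is isolated with probability at least $c$. Hence, with probability at least $c/2$, the sum of the $f_i$ over isolated $i$ is at least $cF_n/2$.

The joint weight of $y$ and the graph is $\prod\phi_i\prod_{\rm edges}(e^{V_{ii'}}-1)$. So, given the graph, the isolated $y_i$ are independent of each other and of the rest, with laws proportional to $\phi_i$. Each has variance at least $cf_i^2$ and range $f_i$. Conditionally on the graph and the other variables, $\E k_n^2\ge c\sum_{\rm isolated}f_i$ and $\E k_n^4\le C(\E k_n^2)^2$. The Paley--Zygmund inequality finishes the proof.
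\end{proof}

\begin{lemma}\label{lem-entropy}
For every $D\ge1$ there is $D'$ with the following property. Let $N$ be large, let $\la\in\GT_N$ have $\la_{\lceil N/2\rceil}=0$, and suppose that the patterns with at most $DN$ turns carry at least half of $P_\la(1^N)$. Then $\|\la\|\le D'N$.
\end{lemma}

\begin{proof}
Constants other than $C_1$ may depend on $D$. Put $s=\|\la\|$ and assume that $s/N$ is large. The columns of $\la^\pm$ have length at most $N/2$. Each of them has a turn, so there are at most $DN$ columns.

A pattern is the same as a pair of semistandard tableaux of shapes $\la^\pm$, with letters at most $N$, such that for each $n$ their first columns together contain at most $n$ letters $\le n$. Fix $L$ and $\eps\le1/16$ with
$$
\log L\ge2C_1+1,\qquad \log\frac1{16\eps}\ge2C_1+1 .
$$
Call a box $z$ of $\la^\pm$ \emph{thin} if $\sigma_z\le\eps N$. Let $s_0$ be the number of thin boxes, and put $A=\sum_{z\text{ thin}}\log(\eps N/\sigma_z)$.

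\emph{Step} 1. Consider a pattern with at most $DN$ turns. Its weight is $e^{O(N)}$. Call a box a \emph{head} if it lies in the first row or its letter exceeds the letter above it by more than one. There are $m\le2DN$ heads, and their positions and letters determine the pattern.

The positions can be chosen in at most $e^{CN\log(s/N)}$ ways. Suppose $m_\ell$ heads are assigned to the line $\ell$. Letters are monotone along a line, so the number of choices of letters is at most
$$
\prod_\ell\binom{N+m_\ell}{m_\ell}\le\prod_\ell\Bigl(\frac{CN}{m_\ell}\Bigr)^{m_\ell}=\prod_{\text{heads }z}\frac{CN}{\sigma_z}\ \prod_\ell\Bigl(\frac{|\ell|}{m_\ell}\Bigr)^{m_\ell}\le C^me^A\Bigl(\frac{2s}m\Bigr)^m .
$$
The last step uses Jensen's inequality and $\sum|\ell|=2s$. By the hypothesis of the lemma,
\begin{equation}\label{eq-few}
\log P_\la(1^N)\le A+CN\log(s/N).
\end{equation}

\emph{Step} 2. The $s-s_0$ boxes that are not thin are covered by the lines longer than $\eps N$, and every line has length at most $DN$. So one of the two diagrams has at least $(s-s_0)/(4DN)$ such rows, or at least that many such columns. In either case its upper left corner contains a rectangle without thin boxes, with $a$ rows and $b$ columns, such that
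$$
L\mid a,\qquad a\le N/8,\qquad b\le N/(8L),\qquad ab\ge c(s-s_0)-CN .
$$

Fill the diagrams as follows. Split each column of the rectangle into runs of $L$ boxes. In run $u\ge0$ of column $j\ge0$ put the letters $2Lu+Lj+y+1,\dots,2Lu+Lj+y+L$, where $y\in\{0,\dots,L-1\}$ is chosen freely for each run. This gives $L^{ab/L}$ semistandard fillings with letters at most $N/2$. In every other box $(i,j)$ that is not thin put $\lceil N/2\rceil+i$.

In each diagram the thin boxes form a translate of a Young diagram, which lies in the first $\eps N$ rows. Fill it with any semistandard tableau in the last $\lfloor N/4\rfloor$ letters. By the hook-content formula there are at least $\prod_{z\text{ thin}}N/(16\sigma_z)$ ways to do so.

The two resulting tableaux are semistandard. Outside the rectangle all letters in row $i$ are at least $N/2+i$, so the condition on first columns holds. Each of these patterns has at most $CN+2s_0+2ab/L$ turns. By Lemma \ref{lem-weights}(ii) and the choice of $L$ and $\eps$,
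$$
\log P_\la(1^N)\ge A+s_0+ab/L-CN\ge A+cs-CN .
$$
Together with \eqref{eq-few}, this bounds $s/N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-nec}]
Condition on all rows of even index and let $F=\sum_{n\text{ odd}}F_n$. Let $Y$ be the sum of $F_n$ over those odd $n$ for which $|k_n|\ge c\sqrt{F_n}$. Then $Y\le F$, and $\E Y\ge cF$ by Lemma \ref{lem-anti}. Hence $\sum k_n^2\ge c^2Y\ge c^3F/2$ with conditional probability at least $c/2$. By Lemma \ref{lem-squares}, $F/N$ is tight. The same holds for even $n$. So, for some $D$, there are at most $DN$ turns with probability at least $1/2$.

Apply Lemma \ref{lem-entropy} to $\la$ shifted by its median $m=\la_{\lceil N/2\rceil}$. We get $\sum|\la_i-m|=O(N)$. Since $|\la|=\sum k_i=O(N)$ by Lemma \ref{lem-squares}, $m$ is bounded. Therefore $\|\la\|=O(N)$.

Finally, each $F_n$ is tight by Lemma \ref{lem-anti}. Every column that is neither empty nor full in $\la^{(K)}$ has a turn before step $K$, so $\la_1^{(K)}-\la_K^{(K)}\le F_1+\dots+F_{K-1}$. As $k_1$ lies between these two entries, $\la^{(K)}$ is tight.
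\end{proof}

\section{Proofs of Theorems \ref{thm1}, \ref{thm2}, \ref{thm3}, and \ref{thm4}}\label{sect7}

\subsection{The Gelfand--Tsetlin graph}

\begin{proof}[Proof of Theorem \ref{thm1}]
Assume (iii). Proposition \ref{prop-suff} gives the uniform convergence of \eqref{eq-ratio} to $\prod\Phi_\om(u_i)$. By Proposition \ref{prop-nec}, the laws of $\la^{(K)}$ are tight. All their limit points have the same function \eqref{eq-gen}, so they coincide. This proves (i).

Condition (i) implies (ii), because $\la^{(1)}=k_1$.

Assume (ii). Then $k_1$ is tight, so $\|\la(N)\|=O(N)$ by Proposition \ref{prop-nec}. Every subsequence contains a Vershik--Kerov subsequence. By Proposition \ref{prop-suff}, all of them have the same function $\Phi_\om$, hence the same $\om$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm3}]
Theorem \ref{thm1} identifies the Martin boundary with $\Om$, and the minimal boundary is contained in it. A coherent system is determined by the law of the exchangeable sequence $k_1,k_2,\dots$. Under $M^{(\om)}$ these variables are independent and identically distributed, and such a law is extreme among exchangeable laws. Hence $M^{(\om)}$ is extreme.

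The function \eqref{eq-gen} of $M^{(\om)}_N$ is $\prod\Phi_\om(u_i)$, so this product has a nonnegative expansion. Conversely, let $\prod_{i\le N}\Phi(u_i)=\sum c_\la P_\la$ with $c_\la\ge0$ for all $N$. Then $M_N(\la)=c_\la P_\la(1^N)$ is a probability measure. Setting $u_N=1$ and using the uniqueness in Section \ref{sect3.1}, we see that these measures are coherent. The $k_i$ are independent, so the system is extreme and $\Phi=\Phi_\om$.

Since $M^{(\om)}$ is extreme, almost every pattern is regular and represents it. Theorem \ref{thm3} now follows from Theorem \ref{thm1}.
\end{proof}

\subsection{The Young graph}

\begin{proof}[Proof of Theorem \ref{thm4}]
The homomorphism $\rho$ determines $(\al,\be)$, by the same argument as for $\Phi_\om$. By compactness it suffices to assume that the frequencies converge and to find the limit.

Let $\langle\,,\rangle$ be Macdonald's scalar product. The number $\langle P_{\kappa/\mu},g_{k_1}\cdots g_{k_r}\rangle$ is the total weight of the tableaux of shape $\kappa/\mu$ and content $k$. For $f\in\Sym$ homogeneous of degree $K$ put
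$$
\phi_n(f)=\langle P_\la,fg_1^{n-K}\rangle/\dim\la .
$$
Then $\phi_n(Q_\mu)=\dim(\la/\mu)/\dim\la$, so we must prove that $\phi_n(f)\to\rho(f)$.

For a skew shape with $K$ boxes put $f[\kappa/\mu]=\langle P_{\kappa/\mu},f\rangle/\dim(\kappa/\mu)$. Let $\Pl$ be the homomorphism $g_j\mapsto1/j!$. Expand $f$ in products of the $g_j$ and apply \eqref{eq-refine}. We see that $f[\kappa/\mu]$ is bounded uniformly in the shape, and
\begin{equation}\label{eq-spread}
f[\kappa/\mu]=\Pl(f)+O(\varrho^L)\quad\text{if all distances between the boxes exceed }L .
\end{equation}

\emph{Step} 1. Write $n=mK+r$ with $0\le r<K$. Take a standard tableau of shape $\la$ with probability $w/\dim\la$ and cut its first $mK$ entries into $m$ blocks of length $K$. Let $O_j$ be the value of $f[\,\cdot\,]$ on the $j$th block. Since $\Sym$ is commutative, $\E O_j=\phi_n(f)$, and
$$
\E\prod_j(1+\vartheta O_j)=\langle P_\la,F^mg_1^r\rangle/\dim\la,\qquad F:=g_1^K+\vartheta f .
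$$
We will show that for all small real $\vartheta$ this is at most $e^{o(n)}(1+\vartheta\rho(f))^m$. Jensen's inequality then gives $\vartheta\phi_n(f)\le\vartheta\rho(f)+C\vartheta^2+o(1)$. Using both signs of $\vartheta$, we get $\phi_n(f)\to\rho(f)$.

\emph{Step} 2. Remove from $\la$ the columns and then the rows whose frequencies exceed a small threshold, and let $\nu$ be what remains. To a removed line of length $\ell$ attach the number $x=\ell/(\pi_1n)$ if it is a row, and $x=\ell/n$ if it is a column. Put
$$
\ga_n=|\nu|/n,\qquad W=\dim\nu\cdot\ga_n^{-|\nu|}\prod_{\text{removed lines}}x^{-\ell}.
$$
We claim that, for any $\eta>0$, there are arbitrarily small thresholds for which
\begin{equation}\label{eq-dim}
\dim\la\ge e^{-\eta n}W\quad\text{for large }n .
\end{equation}

Fix a small $y>0$ and regard $\la$ as a signature of length $N=\lfloor n/y\rfloor$. It is a Vershik--Kerov sequence with parameters $y\al_i$, $y\be_i$, $y\ga$. By Lemma \ref{lem-weights}(iii), the tableaux with content $k$ have total weight at most $\dim\la\prod_{k_i\ge2}C^{k_i}$. Hence
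$$
P_\la(1^N)\le\dim\la\cdot y^{-n}(1+y+Cy^2)^N\le\dim\la\cdot(e/y)^ne^{Cyn}.
$$
On the other hand, $H_{\rm row}(a)=a\log(e\pi_1/a)+O(a^2)$ and $H_{\rm col}(a)=a\log(e/a)+O(a^2)$. So Lemma \ref{lem-lower} and \eqref{eq-thin1}, with threshold $\eps/y$ and small $\eps$ chosen as in \eqref{eq-goodeps}, give
$$
P_\la(1^N)\ge W(e/y)^ne^{-Cyn-\eta n/2}.
$$
Taking $y$ small proves \eqref{eq-dim}.

\emph{Step} 3. Let $\rho_0$ be the homomorphism with $\sum\rho_0(g_j)u^j=\prod_{\rm rows}\Pi(xu)\prod_{\rm columns}(1+xu)$, the products being over the removed lines. Put $\kappa_0=\rho_0(g_1)=1-\ga_n$. Then $0\le\rho_0(g_j)\le(C\kappa_0)^j$. Let $\sharp$ be the endomorphism of $\Sym$ with $g_k^\sharp=\sum_j\rho_0(g_{k-j})g_j$.

The series $G=\prod_{\rm rows}\bigl(\sum_jx^jg_j\bigr)\prod_{\rm columns}\bigl(\sum_jx^je_j\bigr)$ satisfies $\langle P_\nu G,h\rangle=\langle P_\nu,h^\sharp\rangle$ for all $h\in\Sym$. For small $\vartheta$, the element $F^mg_1^r$ pairs nonnegatively with every Macdonald function. So Lemma \ref{lem-peel} and the Pieri rules give
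$$
\langle P_\la,F^mg_1^r\rangle\le e^{o(n)}\prod x^{-\ell}\cdot\langle P_\nu,(F^\sharp)^m(g_1+\kappa_0)^r\rangle .
$$

Let $F^\sharp_k$ be the component of degree $k$ of $F^\sharp=(g_1+\kappa_0)^K+\vartheta f^\sharp$. If $|\vartheta|$ is less than a constant depending only on $f,q,t$, then $\Pl(F_k^\sharp)$ and all values $F^\sharp_k[\,\cdot\,]$ are within a factor $2$ of $\binom Kk\kappa_0^{K-k}$.

Expand the last scalar product as a sum over standard tableaux $T$ of shape $\nu$, cut into $m$ blocks of sizes $k\le K$ and one last block of size at most $r$. Each of the $m$ blocks contributes $F^\sharp_k[\,\cdot\,]$. If it contains no crowded entry, this equals $\Pl(F_k^\sharp)(1+O(\varrho^L))$ by \eqref{eq-spread}. In any case it is at most $4\Pl(F^\sharp_k)$. Choose $L$ large, $\de$ small, and then the threshold small. Lemma \ref{lem-crowded}, with $n$ in place of $N$, shows that replacing all these factors by $\Pl(F_k^\sharp)$ costs at most $e^{\eta n}$. Summing over the block sizes and using $\ga_n+\kappa_0=1$, we get
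$$
\langle P_\la,F^mg_1^r\rangle\le e^{2\eta n}\,W\Bigl(\sum_k\ga_n^k\Pl(F_k^\sharp)\Bigr)^m=e^{2\eta n}\,W\,\bigl(1+\vartheta\rho_n(f)\bigr)^m .
$$
Here $\rho_n$ is the homomorphism whose generating series is that of $\rho_0$ multiplied by $e^{\ga_nu}$. For a small threshold and large $n$, the number $\rho_n(f)$ is as close to $\rho(f)$ as we wish. Dividing by \eqref{eq-dim} gives the bound required in Step 1.
\end{proof}

\begin{remark}
Let $q=0$ and $t=1/p$, where $p$ is a prime power. Up to a factor depending only on the shape, $w(T)$ counts the upper unitriangular matrices over $\mathbb F_p$ whose upper left corners have the Jordan types recorded by $T$ (see \cite{GKV,BP}). So Theorem \ref{thm4} says that the Jordan types of the fixed corners of a uniformly random unitriangular matrix of type $\la(n)$ converge in law exactly when the row and column frequencies of $\la(n)$ converge.
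\end{remark}

\end{document}
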